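\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The roughening transition of the inverse-square $q$-SOS chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integer-valued height functions on $\Z$ with energy
$$\beta\sum_{i<j}\frac{|\phi_i-\phi_j|^q}{(j-i)^2},\qquad 0<q<2.$$
We prove that there is a roughening transition at some $\beta_c\in(0,\infty)$ and that it is discontinuous: the heights are tight if and only if $\beta\ge\beta_c$. For every $\beta<\beta_c$, the height at the centre of a chain of length $N$ is asymptotically Gaussian, and its variance is asymptotic to an explicit multiple of $(\log N)^{2/q}$. The previous bounds for this variance were a constant from below and a power of $N$ from above.
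\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

The subject of this article is the one-dimensional interface model with Hamiltonian
\[
H(\phi)=\beta\sum_{i<j}J_{ij}|\phi_i-\phi_j|^q,\qquad J_{ij}=|i-j|^{-2},
\]
where $0<q<2$ and $\beta>0$. For a finite set $\Lambda\subset\Z$, let $\mu_\Lambda$ be the probability measure proportional to $e^{-H}$ on the functions $\phi:\Z\to\Z$ that vanish outside $\Lambda$. For real $N\ge0$ we put $\Lambda_N=[-N,N]\cap\Z$ and $\mu_N=\mu_{\Lambda_N}$.

This is the long-range $q$-solid-on-solid ($q$-SOS) chain with decay exponent $2$. For $q=2$ it is known to be rough at high temperature and localised at low temperature \cite{KH,FZ,Ga}. For $q<2$, to our knowledge, neither phase has been established. We prove that both occur, and we determine the fluctuations throughout the rough phase. They are described by
\begin{equation}\label{rho}
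\rho(x):=\left(\frac{\log x}{\pi^2\beta\gamma_q}\right)^{2/q},\qquad x>1,
\end{equation}
where $\gamma_q$ is the $q$-th absolute moment of the standard Gaussian law $\mathcal N(0,1)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $0<q<2$. There is $\beta_c=\beta_c(q)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\beta<\beta_c$. Then, under $\mu_N$ and as $N\to\infty$,
\[
\frac{\mu_N(\phi_0^2)}{\rho(N)}\to\frac12,\qquad \frac{\phi_0}{\sqrt{\rho(N)/2}}\Longrightarrow\mathcal N(0,1).
\]
Moreover, as $r\to\infty$ with any $N\ge2r$,
\[
\frac{\phi_r-\phi_0}{\sqrt{\rho(r)}}\Longrightarrow\mathcal N(0,1),\qquad
\frac{\mu_N(|\phi_r-\phi_0|^q)}{\log r}\to\frac1{\pi^2\beta}.
\]
\item[(ii)] Let $\beta\ge\beta_c$. Then $\mu_N$ converges weakly to a translation invariant probability measure $\mu$ on $\Z^\Z$, and $\mu(\phi_0=0)>0$. If in addition $q\ge1$, or if $\beta$ is large enough, then $\sup_N\mu_N(\phi_0^2)<\infty$.
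\end{enumerate}
\end{theorem}

\subsection{Comments on the result}
The critical point belongs to the localised phase. The order parameter $\lim_N\mu_N(\phi_0=0)$ therefore jumps at $\beta_c$, as the magnetisation does in the inverse-square Ising chain \cite{ACCN}.

For the solid-on-solid chain proper, $q=1$, the variance in the rough phase is asymptotic to $(\log N)^2/(4\pi^3\beta^2)$. The last limit in (i) does not depend on $q$. We also show that (i) holds, with the same constants and for every $\beta$, when the heights are real. In the terminology of \cite{Ga}, the integers are thus invisible in these limits for all $\beta<\beta_c$.

Formula \eqref{rho} has a simple interpretation. If increments over distance $r$ have variance $\rho(r)$, then the potential acts at that distance like a quadratic one with stiffness
\begin{equation}\label{eps}
\e(r):=\beta q\gamma_q\,\rho(r)^{q/2-1}.
\end{equation}
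The function \eqref{rho} solves the resulting self-consistency equation
\begin{equation}\label{ode}
r\rho'(r)=\frac{2}{\pi^2\e(r)}.
\end{equation}
We prove the two inequalities in \eqref{ode} by separate iterations, each with contraction exponent $1-q/2$.

We do not compute $\beta_c$. For $q<1$ we prove tightness for all $\beta\ge\beta_c$, but boundedness of the variance only for large $\beta$.

\subsection{Known results}
Consider couplings $|i-j|^{-\alpha}$. For $q=2$ and $\alpha=2$, logarithmic roughness goes back to Kjaer and Hilhorst \cite{KH}, who solved a special case by duality. Fr\"ohlich and Zegarlinski \cite{FZ} proved localisation at low temperature, and Garban \cite{Ga} found the scaling limit at high temperature. The Gaussian chain with other exponents is treated in \cite{Ga,CDL}, and with a random field in \cite{CDFL}.

For $q\in[1,2]$ and $\alpha>2$, qualitative delocalisation is proved in \cite{CELR}. The work closest to ours is that of Coquille, Dario and Le Ny \cite{CDL}, who bound the variance for all $q\in(0,2)$ and $\alpha>1$. Their Hamiltonian is summed over ordered pairs, which changes $\beta$ by a factor $2$. At $\alpha=2$ they obtain
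\[
c\le\mu_N(\phi_0^2)\le CN^{\min\{4/q-2,\,1\}},
\]
and they leave the true order of the fluctuations as an open question. Theorem \ref{main} answers it at this exponent. For nearest-neighbour $q$-SOS models in the plane we refer to \cite{AHPS,OS,DEG}.

The proof uses several known techniques. Our correlation inequalities are those of Ginibre \cite{Gi} and of Messager, Miracle-Sol\'e and Pfister \cite{MMP}; see also \cite{FP}. The FKG property of Gaussian mixtures is due to Sellke \cite{Se} and is also used in \cite{CDL}. Turning a bound on increments into quadratic coercivity of a subquadratic energy, and then iterating, is the method of \cite{GL} and \cite[Sections 3 and 4]{GLT} for the fractional $p$-Laplacian with $p<2$. We apply it with second moments in place of H\"older seminorms. Our lower bound rests on a variant of the Hammersley--Chapman--Robbins inequality \cite{CR}. The renormalisation at low temperature follows Duminil-Copin, Garban and Tassion \cite{DGT}, whose argument goes back to \cite{NS}.

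\textbf{Plan of the paper:} Section 2 contains the correlation inequalities. In Section 3 we iterate a coercivity estimate and obtain the sharp upper bound for the variance at all temperatures. In Section 4 we prove the matching lower bound under a condition on a single finite volume. Section 5 deals with low temperatures, and Section 6 assembles the proof of Theorem \ref{main}.

\section{Preliminaries}

We first fix the notation. The constants $c,C>0$ may depend on $q$ and $\beta$ and may change from line to line. We write $\F_{B^c}$ for the $\sigma$-algebra generated by the heights outside $B$. Pairs $\{i,j\}$ are called edges. All finite-volume measures below are even and have finite moments of all orders. Put
\[
g_N(\theta)=\mu_N(\cos\theta\phi_0),\qquad p_N=\mu_N(\phi_0=0)=\frac1{2\pi}\int_{-\pi}^\pi g_N(\theta)\,d\theta .
\]
Since $0<q<2$, there is $a_q>0$ such that
\begin{equation}\label{levy}
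|t|^q=a_q\int_\R(1-\cos\theta t)\,|\theta|^{-1-q}\,d\theta .
\end{equation}
Averaging over a centred Gaussian $t$ of variance $R$ and differentiating in $R$, we get
\begin{equation}\label{gauss}
a_q\int_\R e^{-R\theta^2/2}|\theta|^{1-q}\,d\theta=q\gamma_qR^{q/2-1}.
\end{equation}

\textbf{Correlation inequalities:} A function on $\Z^n$ or $\R^n$ is of \emph{cosine type} if it has the form
\[
U(\phi)=\int\big(1-\cos\ip{k(z)}{\phi}\big)\,\lambda(dz)
\]
for a $\sigma$-finite measure $\lambda$ and a measurable map $k$ with values in $\R^n$. By \eqref{levy}, $H$ is of cosine type. The next lemma is the inequality of \cite{Gi,MMP}. We include the proof because our spin spaces are not compact.

\begin{lemma}\label{mmp}
Let $U$ be as above and let
\[
U'(\phi)=\int\kappa(z)\big(1-\cos(\ip{k(z)}\phi-\omega(z))\big)\,\lambda(dz),
\]
where $\kappa$ and $\omega$ are measurable and $0\le\kappa\le1$. Suppose that $e^{-U}$ and $e^{-U'}$ can be normalised, both on $\Z^n$ or both on $\R^n$, and denote the expectations by $\E$ and $\E'$. Then
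\[
\big|\E' e^{\ii\ip t\phi}\big|\le\E\cos\ip t\phi\qquad\text{for all }t\in\R^n .
\]
\end{lemma}

\begin{proof}
By dominated convergence we may assume that $\lambda$ is finite and that both weights carry an extra factor $e^{-\delta|\phi|^2}$. Let $\phi,\phi'$ be independent samples of the two measures, and write $\phi=u-v$, $\phi'=u+v$. On $\Z^n$, the variables $u,v$ run over a common coset of $\Z^n$ in $\frac12\Z^n$, and we treat each coset separately. With $A_u=\ip ku-\omega/2$,
\[
\cos\ip k\phi+\kappa\cos(\ip k{\phi'}-\omega)=(1+\kappa)\cos A_u\cos A_v+(1-\kappa)\sin A_u\sin A_v .
\]
This is a positive semidefinite kernel in $(u,v)$. Since $|\phi|^2+|\phi'|^2=2|u|^2+2|v|^2$, the joint weight is also such a kernel, by the Schur product theorem. For any $a\in\R$,
\[
\cos\ip t\phi-\cos(\ip t{\phi'}-a)=2\sin\big(\ip tu-\tfrac a2\big)\sin\big(\ip tv-\tfrac a2\big).
\]
Hence the left-hand side has non-negative expectation, and we optimise over $a$.
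\end{proof}

We will use three consequences.

\emph{Monotonicity.} For a Hamiltonian of cosine type, $\E\cos\ip t\phi$ is non-negative, and it increases when a term of cosine type is added. Letting $t\to0$, we see that $\E\ip t\phi^2$ decreases. The same holds when we impose a constraint $\phi_i=0$, $\phi_i=\phi_j$ or $\phi_i\in\Z$, since each is obtained by adding such a term and sending its coefficient to infinity. In particular, $g_N$ and $p_N$ are non-increasing in $N$ and non-decreasing in $\beta$.

\emph{Boundary conditions.} Conditioning on $\F_{B^c}$ only introduces phases $\omega$. Thus, if $B\subset\Lambda$ and $t$ is supported in $B$, then
\begin{equation}\label{bc}
\big|\mu_\Lambda(e^{\ii\ip t\phi}\mid\F_{B^c})\big|\le\mu_B(\cos\ip t\phi).
\end{equation}

\emph{Point probabilities.} If $B=i+\Lambda_m\subset\Lambda$, then \eqref{bc} and Fourier inversion give
\begin{equation}\label{point}
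\mu_\Lambda(\phi_i=k\mid\F_{B^c})\le p_m\qquad\text{for all }k\in\Z .
\end{equation}

\section{Improved coercivity}

Here we show that a bound for the increments at one distance yields quadratic coercivity at that distance, which in turn bounds the increments at larger distances. By monotonicity it suffices to work with real heights and finitely many edges.

\begin{lemma}\label{cov}
Consider the probability measure on $\R^n$ proportional to $\exp(-\sum_{\ell=1}^LK_\ell|\ip{b_\ell}\phi|^q)$, where $K_\ell>0$ and the $b_\ell$ span $\R^n$. Let $\Sigma$ be its covariance matrix. Then, for $t\in\R^n$ and $b\ne0$,
\begin{align}
\E\cos\ip t\phi&\ge e^{-\ip t{\Sigma t}/2},\label{jensen}\\
\Cov\big(\ip t\phi^2,|\ip b\phi|^q\big)&\ge q\gamma_q\ip b{\Sigma b}^{q/2-1}\ip t{\Sigma b}^2.\label{covineq}
\end{align}
\end{lemma}

\begin{proof}
We have $e^{-K_\ell|x|^q}=\int_0^\infty e^{-\xi x^2/2}\pi_\ell(d\xi)$ for a one-sided stable law $\pi_\ell$. So $\phi$ is a mixture of centred Gaussian vectors with covariances $A(\xi)^{-1}$, where $A(\xi)=\sum_\ell\xi_\ell b_\ell b_\ell^{T}$. Jensen's inequality gives \eqref{jensen}.

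The law of $\xi$ has a density proportional to $\det A(\xi)^{-1/2}$ with respect to $\bigotimes_\ell\pi_\ell$. The mixed second derivatives of the logarithm of this density are $\frac12\ip{b_\ell}{A^{-1}b_{\ell'}}^2\ge0$. By the FKG inequality for log-supermodular densities \cite{KR}, decreasing functions of $\xi$ are positively correlated. Put $X=\ip t\phi$ and $Y=\ip b\phi$, and let $R=\ip b{A^{-1}b}$ and $Q=\ip t{A^{-1}b}$. Both $\E(X^2\mid\xi)$ and $\E(|Y|^q\mid\xi)$ are decreasing in $\xi$. Hence
\[
\Cov(X^2,|Y|^q)\ge\E\Cov(X^2,|Y|^q\mid\xi)=q\gamma_q\,\E\big(Q^2R^{q/2-1}\big).
\]
For the equality we used that, given $\xi$, the variable $X-QY/R$ is independent of $Y$, and that $\gamma_{q+2}=(q+1)\gamma_q$. Finally, the Cauchy--Schwarz and Jensen inequalities give
$(\E Q)^2\le\E(Q^2R^{q/2-1})\,(\E R)^{1-q/2}$.
\end{proof}

Put $c_1=(\beta q^2\gamma_q/2)^{2/q}$ and define recursively, for integers $r\ge2$,
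\begin{equation}\label{rec}
R_r=\frac1\pi\int_0^\pi\frac{1-\cos kr}{\sum_{1\le l\le r/2}c_l(1-\cos kl)}\,dk,\qquad
c_r=\beta q\gamma_q\,r^{-2}R_r^{q/2-1}.
\end{equation}
For finitely supported $f:\Z\to\R$, let $\D_r(f)=\sum_{1\le l\le r}c_l\sum_i(f_{i+l}-f_i)^2$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{res}
(f_{i+r}-f_i)^2\le R_r\,\D_{r/2}(f).
\end{equation}

\begin{proposition}\label{upper}
For every finite $\Lambda$, every $i$ and every $r\ge2$,
\begin{equation}\label{up1}
\mu_\Lambda\big((\phi_{i+r}-\phi_i)^2\big)\le R_r,\qquad
\mu_\Lambda\big(\cos\theta(\phi_{i+r}-\phi_i)\big)\ge e^{-R_r\theta^2/2}.
\end{equation}
If $\Lambda\subset\Lambda_N$ with $N$ an integer, then also
\begin{equation}\label{up2}
\mu_\Lambda(\phi_i^2)\le\tfrac12R_{4N+2},\qquad
\mu_\Lambda(\cos\theta\phi_i)\ge e^{-R_{4N+2}\theta^2/4}.
\end{equation}
The same bounds hold for real heights.
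\end{proposition}

\begin{proof}
Let $\Sigma_r$ be the covariance matrix of the real-valued model in $\Lambda$ in which only edges of length at most $r$ are kept. We claim that
\begin{equation}\label{coerc}
\ip f{\Sigma_r^{-1}f}\ge\D_r(f)\qquad\text{for all $f$ supported in }\Lambda .
\end{equation}
Multiply the couplings of length exactly $r$ by $s\in(0,1]$ and call the covariance $\Sigma(s)$. Let $b$ run over the vectors representing the functionals $f\mapsto f_{i+r}-f_i$ with $\{i,i+r\}\cap\Lambda\ne\emptyset$. With $t=\Sigma(s)^{-1}f$, inequality \eqref{covineq} gives
\begin{equation}\label{diff}
\frac d{ds}\ip f{\Sigma(s)^{-1}f}=\frac\beta{r^2}\sum_b\Cov\big(\ip t\phi^2,|\ip b\phi|^q\big)
\ge\frac{\beta q\gamma_q}{r^2}\sum_b\ip b{\Sigma(s)b}^{q/2-1}\ip bf^2 .
\end{equation}

\textbf{Step 1: The case $r=1$.} By scaling, $\Sigma(s)=s^{-2/q}\Sigma_1$. With $R=\max_b\ip b{\Sigma_1b}$, inequality \eqref{diff} at $s=1$ implies
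\[
\ip f{\Sigma_1^{-1}f}\ge c_1^{q/2}R^{q/2-1}\sum_b\ip bf^2 .
\]
Hence $R\le c_1^{-q/2}R^{1-q/2}$, that is, $R\le1/c_1$. Inserting this above gives \eqref{coerc}.

\textbf{Step 2: Induction.} Let $r\ge2$ and assume \eqref{coerc} for $r-1$. By \eqref{diff}, $\Sigma(s)^{-1}\ge\Sigma_{r-1}^{-1}\ge\D_{r/2}$ as quadratic forms. Thus $\ip b{\Sigma(s)b}\le R_r$ by \eqref{res}. Since $q<2$, the right-hand side of \eqref{diff} is at least $c_r\sum_b\ip bf^2$. Integration over $s$ proves \eqref{coerc}.

\textbf{Step 3: Conclusion.} The bounds \eqref{up1} follow from \eqref{res}, \eqref{coerc}, \eqref{jensen} and monotonicity. For \eqref{up2}, let $r=4N+2$ and $i\in\Lambda$, and apply \eqref{res} to $f-f(\cdot-r)$. The supports of the two terms are more than $r/2$ apart, so $4f_i^2\le2R_r\D_{r/2}(f)$. We conclude as before.
\end{proof}

\begin{proposition}\label{asym}
We have $\limsup_{r\to\infty}R_r/\rho(r)\le1$.
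\end{proposition}

\begin{proof}
For an integer $l_0\ge2$, let $R_r^{(l_0)}$ be the integral in \eqref{rec} with $c_l$ replaced by $0$ for $1<l<l_0$ and by $\e(l)l^{-2}$ for $l\ge l_0$. The function $\e$ from \eqref{eps} is decreasing and slowly varying.

\textbf{Step 1: $\limsup_r R_r^{(l_0)}/\rho(r)\le1$.} Denote the denominator of the integrand by $D(k)$, and fix $\delta\in(0,1)$. Recall that $\int_0^\infty(1-\cos x)x^{-2}dx=\pi/2$. We can therefore choose $L\ge1$ large and then $k_0$ small so that, for $2L/r\le k\le k_0$,
\[
D(k)\ge\e(L/k)\sum_{l_0\le l\le L/k}\frac{1-\cos kl}{l^2}\ge(1-\delta)\frac\pi2\,k\,\e(1/k).
\]
This range contributes at most
\[
\frac2{(1-\delta)\pi^2}\int_{2L/r}^{k_0}\frac{1-\cos kr}{k\,\e(1/k)}\,dk\le\frac{\rho(r)}{1-\delta}+\frac C{\e(r)}.
\]
Here we used \eqref{ode} for the main term. For the oscillating term we used that $1/(k\e(1/k))$ is decreasing.

For $k\le2L/r$ and large $r$, the terms $l_0\le l\le r/(2L)$ give $D(k)\ge c\,\e(r)k^2r$. So this range contributes at most $C/\e(r)$. For $k\ge k_0$ we have $D(k)\ge c_1(1-\cos k_0)$, and the contribution is bounded. The constants may depend on $L$ and $k_0$, but not on $r$. Since $1/\e(r)=o(\rho(r))$, the claim follows.

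\textbf{Step 2: Iteration.} Let $B\ge1$. If $R_l\le B\rho(l)$ for $l_0\le l\le r/2$, then \eqref{rec} gives
\begin{equation}\label{contr}
R_r\le B^{1-q/2}R_r^{(l_0)}.
\end{equation}
By Step 1 there is $C_0\ge1$ with $R_r^{(2)}\le C_0\rho(r)$ for all $r\ge2$. Induction and \eqref{contr} show that $R_r\le C_0^{2/q}\rho(r)$. Hence $B_*=\max\{1,\limsup_r R_r/\rho(r)\}$ is finite. Applying \eqref{contr} with $B>B_*$ and $l_0$ large, and letting $B\downarrow B_*$, we obtain $B_*\le B_*^{1-q/2}$. Thus $B_*=1$.
\end{proof}

In particular, $\mu_\Lambda(\phi_i^2)\le C\log^{2/q}(N+2)$ whenever $\Lambda$ lies in an interval of length $N$. We use this below without further mention.

\section{The rough phase}

We now bound $g_N$ from above. As the heights are integers, we cannot differentiate along smooth shifts. Instead we take differences along indicator functions of intervals, and average over the interval.

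Let $\sigma(\theta)=2(1-\cos\theta)$. By \eqref{levy}, the second difference of the potential is
\[
\psi(t):=|t+1|^q+|t-1|^q-2|t|^q=\int_\R\cos(\theta t)\,\nu(d\theta),\qquad
\nu(d\theta)=a_q\sigma(\theta)|\theta|^{-1-q}d\theta .
\]
The measure $\nu$ has mass $2$, so $|\psi|\le2$. Also $|\psi(t)|\le C(1+|t|)^{q-2}$. Fix $\zeta$ with
\[
1-q/2<\zeta<\min\{1,2-q\}.
\]
Then $\psi\in\ell^{1/\zeta}(\Z)$, and we define
\[
\tau_m=\int_\R g_m^2\,d\nu,\qquad \eta_m=\|\psi\|_{\ell^{1/\zeta}(\Z)}\,p_m^\zeta .
\]
If $B=i+\Lambda_m\subset\Lambda$ and $j\notin B$, then \eqref{point} and H\"older's inequality yield
\begin{equation}\label{eta}
\mu_\Lambda\big(|\psi(\phi_i-\phi_j+1)|\;\big|\;\F_{B^c}\big)\le\eta_m .
\end{equation}
The finite-volume condition for roughness is
\begin{equation}\label{R}
\beta\eta_{m_0}<\tfrac18\quad\text{for some integer }m_0\ge0 .
\end{equation}
When \eqref{R} is assumed, constants may also depend on $m_0$.

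\begin{lemma}\label{two}
Let $m\ge1$ and $r=|i-j|\ge4m$. Suppose that $B=i+\Lambda_m$ and $B'=j+\Lambda_m$ lie in $\Lambda$. Then
\[
\big|\mu_\Lambda(e^{\ii\theta(\phi_i-\phi_j)})\big|\le g_m(\theta)^2+C\,\frac mr\sqrt{\log r}.
\]
\end{lemma}

\begin{proof}
By \eqref{bc} we may assume that $\Lambda=B\cup B'$. Then $\mu_\Lambda$ is proportional to $e^V\mu'$, where $\mu'=\mu_B\otimes\mu_{B'}$ and
\[
V=\beta\sum_{x\in B,\,y\in B'}J_{xy}\big(|\phi_x|^q+|\phi_y|^q-|\phi_x-\phi_y|^q\big).
\]
The two relative entropies between $\mu_\Lambda$ and $\mu'$ add up to $\mu_\Lambda(V)-\mu'(V)$. By Pinsker's inequality,
\[
\|\mu_\Lambda-\mu'\|_{\ell^1}^2\le\mu_\Lambda(|V|)+\mu'(|V|)\le C\,\frac{m^2}{r^2}\log r .
\]
Under $\mu'$ the expectation in the statement equals $g_m(\theta)^2$.
\end{proof}

For integers $0\le x\le y\le N$, put
\[
S_{xy}=\beta\sum_{|i|\le x,\,|j|>y}J_{ij}\,\psi(\phi_i-\phi_j+1),\qquad W_{xy}=\sum_{|i|\le x,\,|j|>y}J_{ij}.
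\]
Define $\overline S_{xy}$ like $S_{xy}$, with $|\psi|$ in place of $\psi$.

\begin{lemma}\label{expm}
Let $m\ge0$ be an integer and $\lambda>0$. If $y-x\ge(m+1)\max\{1,8\beta\lambda\}$, then
\begin{equation}\label{exp1}
\mu_N\big(e^{\lambda\overline S_{xy}}\big)\le e^{2\lambda\beta\eta_mW_{xy}}.
\end{equation}
If \eqref{R} holds, then for all $0\le x\le y\le N$,
\begin{equation}\label{exp2}
\mu_N\big(e^{\overline S_{xy}}\big)\le Ce^{W_{xy}/4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\overline S_{xy}=\sum_{|i|\le x}f_i$, where $f_i$ collects the terms with first index $i$. Then
\[
0\le f_i\le2\beta w_i,\qquad w_i:=\sum_{|j|>y}J_{ij}\le\frac4{y-|i|+1}.
\]
Under the first assumption, $\lambda(m+1)f_i\le1$. Since $e^z\le1+2z$ on $[0,1]$, estimate \eqref{eta} gives
\[
\mu_N\big(e^{\lambda(m+1)f_i}\mid\F_{(i+\Lambda_m)^c}\big)\le e^{2\lambda(m+1)\beta\eta_mw_i}.
\]
If $i'\ne i$ and $i'\equiv i$ modulo $m+1$, then $f_{i'}$ is $\F_{(i+\Lambda_m)^c}$-measurable. By successive conditioning, the last bound therefore multiplies over each residue class. H\"older's inequality over the $m+1$ classes gives \eqref{exp1}.

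For \eqref{exp2}, take $m=m_0$ and $\lambda=1$. Discard the sites with $y-|i|<(m_0+1)\max\{1,8\beta\}$. Their number is bounded, and each has $f_i\le8\beta$. Apply \eqref{exp1} to the remaining sum.
\end{proof}

The following estimate is the main step of the lower bound.

\begin{proposition}\label{key}
Assume \eqref{R} and let $0<\delta\le\frac14$. There are $c,C>0$, depending also on $\delta$, such that the following holds for all large real $n$. With $m=e^n$ and $N=e^{(1+\delta)n}$, and for all $\theta$,
\[
\sigma(\theta)\,g_N(\theta)^2\le\Xi_n\,\big(g_m(\theta)^2-g_N(\theta)^2\big)+e^{-cn},
\qquad\text{where }\ \Xi_n=\frac{\pi^2\beta\tau_m+C\eta_m^2}{\delta(1-2\delta)n}.
\]
\end{proposition}

\begin{proof}
For an integer $0\le x\le N$, let $h_x$ be the indicator function of $\Lambda_x$. The law of $\phi+h_x$ has density $L_x=e^{H(\phi)-H(\phi-h_x)}$ with respect to $\mu_N$. Let $u$ be uniformly distributed on the interval
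\[
[(1+\delta^2)n,\,(1+\delta-\delta^2)n],\qquad\text{of length }\ell=\delta(1-2\delta)n .
\]
Let $M$ be the average of $L_{\lfloor e^u\rfloor}$ over $u$. Then
\begin{equation}\label{shift}
\mu_N(M)=1,\qquad\mu_N\big(e^{\ii\theta\phi_0}(M-1)\big)=(e^{\ii\theta}-1)g_N(\theta).
\end{equation}

\textbf{Step 1: The variance of $M$.} We show that
\begin{equation}\label{varM}
\Var M\le\Xi_n+e^{-cn}.
\end{equation}
For $x\le y$, the substitution $\phi\mapsto\phi+h_x+h_y$ gives
\[
\mu_N(L_xL_y)=\mu_N\big(e^{H(\phi+h_x+h_y)-H(\phi+h_x)-H(\phi+h_y)+H(\phi)}\big)=\mu_N(e^{S_{xy}}).
\]
Let $u'$ be an independent copy of $u$, and let $x\le y$ be the integer parts of $e^u,e^{u'}$ in increasing order. Write $S,\overline S,W$ for $S_{xy},\overline S_{xy},W_{xy}$. Then $\Var M$ is the average of $\mu_N(e^S)-1$ over $u,u'$. The density of $d=|u-u'|$ is at most $2/\ell$. Since $\sum_{l>k}l^{-2}\le(k+\frac12)^{-1}$,
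\begin{equation}\label{W}
W\le2\sum_{l=y-x}^{y+x}\frac1{l+1/2}.
\end{equation}
Put $d_0=e^{-\delta^2n/4}$.

\emph{The case $d<d_0$.} By \eqref{W},
\[
W\le C+2\log\frac{y+x+1}{y-x+1}\le C+2\log\frac1d .
\]
So $\mu_N(e^S)\le Cd^{-1/2}$ by \eqref{exp2}, and this case contributes at most $Cd_0^{1/2}$.

\emph{The case $d\ge d_0$.} Now $y-x\ge e^{(1+\delta^2/2)n}$, and \eqref{W} yields
\[
W\le2\log\frac{y+x+1}{y-x}\le\mathcal W(d)+e^{-cn},\qquad\mathcal W(d):=2\log\coth\frac d2 .
\]
In particular $W\le Cn$. We use $e^S-1\le S+\overline S^2e^{\overline S}$.

Consider the linear term. The pairs with $|j|>N/2$ contribute at most $Cx/N\le Ce^{-\delta^2n}$ to $S$. For the other pairs, Lemma \ref{two} gives
\[
\mu_N\big(\psi(\phi_i-\phi_j+1)\big)\le\int\big|\mu_N(e^{\ii\theta(\phi_i-\phi_j)})\big|\,\nu(d\theta)\le\tau_m+e^{-cn}.
\]
Thus $\mu_N(S)\le\beta\tau_m\mathcal W(d)+e^{-cn}$. Since
\[
\int_0^\infty\mathcal W=4\sum_{k\text{ odd}}k^{-2}=\frac{\pi^2}2,
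\]
the linear term contributes at most $\pi^2\beta\tau_m/\ell+e^{-cn}$.

For the remainder, apply \eqref{exp1} with $\lfloor m\rfloor$, first for $\lambda=(\beta\eta_mW+d_0)^{-1}$ and then for $\lambda=2$. Both choices are admissible for large $n$, because $1/d_0=e^{\delta^2n/4}$. Using $\beta\eta_m\le\frac18$, we obtain
\[
\mu_N(\overline S^4)\le C(\eta_mW+d_0)^4,\qquad\mu_N(e^{2\overline S})\le e^{W/2}.
\]
By the Cauchy--Schwarz inequality,
\[
\mu_N(\overline S^2e^{\overline S})\le C\big(\eta_m^2\mathcal W(d)^2+e^{-cn}\big)\coth^{1/2}(d/2).
\]
The function $\mathcal W(d)^2\coth^{1/2}(d/2)$ is integrable on $(0,\infty)$, and $\coth^{1/2}(d/2)$ has bounded average. So the remainder contributes at most $C\eta_m^2/\ell+e^{-cn}$. This proves \eqref{varM}. In particular, $\mu_N(M^2)\le C$.

\textbf{Step 2: $M$ hardly depends on the heights in $\Lambda_m$.} We have
\[
\log L_x=\beta\sum_{|i|\le x<|j|}J_{ij}\big(|\phi_i-\phi_j|^q-|\phi_i-\phi_j-1|^q\big).
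\]
Define $M'$ like $M$, but omit the terms with $|i|\le m$ from this sum. Then $M'$ is $\F_{\Lambda_m^c}$-measurable, and
\[
|\log M-\log M'|\le V:=C\sum_{|i|\le m}\ \sum_{|j|>e^{(1+\delta^2)n}}J_{ij}(1+|\phi_i|+|\phi_j|).
\]
Moreover, $\mu_N(V)\le Cn^{1/q}e^{-\delta^2n}$. For $T>0$, the map $s\mapsto\min\{e^s,T\}$ is $T$-Lipschitz, so
\[
\mu_N\big(|M-\min\{M',T\}|\big)\le\frac{\mu_N(M^2)}T+T\mu_N(V).
\]
Take $T=e^{\delta^2n/2}$ and put $\widetilde M=\mu_N(M\mid\F_{\Lambda_m^c})$. Conditional expectation is a contraction in $L^1$, and hence
\begin{equation}\label{Mtilde}
\mu_N(|M-\widetilde M|)\le2\mu_N\big(|M-\min\{M',T\}|\big)\le e^{-cn}.
\end{equation}

\textbf{Step 3: Conclusion.} Let $F=\mu_N(e^{\ii\theta\phi_0}\mid\F_{\Lambda_m^c})$. Its mean is $g_N(\theta)$, and $|F|\le g_m(\theta)$ by \eqref{bc}. So $\Var F\le g_m^2-g_N^2$. By \eqref{shift} and \eqref{Mtilde},
\[
\sqrt\sigma\,g_N\le\big|\mu_N\big(F(\widetilde M-1)\big)\big|+e^{-cn}\le\sqrt{(g_m^2-g_N^2)\Var M}+e^{-cn}.
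\]
We square this and insert \eqref{varM}.
\end{proof}

Iterating Proposition \ref{key} gives first the order of the fluctuations and then the constant.

\begin{proposition}\label{lower}
If \eqref{R} holds, then $p_N\to0$ and, for all $z\in\R$,
\[
\limsup_{N\to\infty}g_N\big(z/\sqrt{\rho(N)}\big)\le e^{-z^2/4}.
\]
\end{proposition}

\begin{proof}
Write $G_n=g_{e^n}^2$ and $\rho_n=\rho(e^n)$. Since $g_m\ge g_N\ge0$, Proposition \ref{key} shows that
\begin{equation}\label{step}
(1+R'\sigma)\,G_{(1+\delta)n}\le G_n+R'e^{-cn}\qquad\text{whenever }\Xi_n\le1/R' .
\end{equation}
The $2\pi$-periodisation of $\nu$ has a density on $[-\pi,\pi]$ which is at most $C|\theta|^{1-q}$ and is asymptotic to $a_q|\theta|^{1-q}$ at the origin.

\textbf{Step 1: The order.} Suppose that $G_n\le2/(1+R\sigma)$ for some $R>0$. Integration over $[-\pi,\pi]$, where $\sigma\ge4\theta^2/\pi^2$, gives
\begin{equation}\label{tp}
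\tau_{e^n}\le CR^{q/2-1},\qquad p_{e^n}\le\min\{1,\,CR^{-1/2}\log(2+R)\}.
\end{equation}
As $\zeta>1-q/2$, it follows that $\eta_{e^n}^2\le CR^{q/2-1}$ for all $R$, and that $\eta_{e^n}^2=o(R^{q/2-1})$ as $R\to\infty$. Take $\delta=\frac14$. Then $\Xi_n\le C_1R^{q/2-1}/n$.

Choose $n_0$ so large that Proposition \ref{key} applies and $(5n/4)^{2/q}e^{-cn}\le1$ for $n\ge n_0$. Then choose $a\in(0,1]$ with
\[
a(5n_0/4)^{2/q}\le\tfrac14,\qquad C_1a^{q/2}(5/4)^{2/q}\le1 .
\]
We claim that
\begin{equation}\label{order}
G_n\le\frac2{1+an^{2/q}\sigma}\qquad\text{for all }n\ge n_0 .
\end{equation}
For $n\le5n_0/4$ the right-hand side is at least $1$. If \eqref{order} holds at $n$, then $\Xi_n\le1/R'$ with $R'=a(5n/4)^{2/q}$, and \eqref{step} gives \eqref{order} at $5n/4$. This proves the claim. By \eqref{tp}, $p_N\to0$.

\textbf{Step 2: The constant.} Define
\[
\Gamma(z)=\limsup_{n\to\infty}G_n(z/\sqrt{\rho_n}),\qquad
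T=\limsup_{n\to\infty}\frac{\tau_{e^n}}{q\gamma_q\rho_n^{q/2-1}} .
\]
By Step 1, $T$ is finite and $\eta_{e^n}^2=o(\rho_n^{q/2-1})$. The bound \eqref{order} justifies the reverse Fatou lemma, which gives
\begin{equation}\label{fatou}
q\gamma_qT\le a_q\int_\R\Gamma(z)|z|^{1-q}\,dz .
\end{equation}
Let $T'>T$ and $\delta\in(0,\frac14]$. Since $n=\pi^2\beta\gamma_q\rho_n^{q/2}$, for large $n$ we have
\[
\Xi_n\le\frac{qT'}{\delta(1-2\delta)\rho_n}.
\]
Apply \eqref{step} at $\theta=z/\sqrt{\rho_n}$, and note that $\rho_{(1+\delta)n}=(1+\delta)^{2/q}\rho_n$. We find
\[
\Gamma\big((1+\delta)^{1/q}z\big)\le\Gamma(z)\Big(1+\frac{\delta(1-2\delta)z^2}{qT'}\Big)^{-1}.
\]
Iterating this and using $\Gamma\le1$, we get
\[
\Gamma(z)\le\prod_{k\ge1}\Big(1+\frac{\delta(1-2\delta)z^2}{qT'(1+\delta)^{2k/q}}\Big)^{-1}.
\]
As $\delta\to0$, the product tends to $e^{-z^2/(2T')}$. Now \eqref{fatou} and \eqref{gauss} give $T\le(T')^{1-q/2}$. This holds for every $T'>T$, so $T\le1$. Letting $T'\downarrow1$, we conclude that $\Gamma(z)\le e^{-z^2/2}$.
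\end{proof}

\section{Localisation at low temperature}

The goal of this section is the following statement.

\begin{proposition}\label{low}
If $\beta$ is large enough, depending on $q$, then $\inf_Np_N\ge\frac12$ and $\sup_N\mu_N(\phi_0^2)<\infty$.
\end{proposition}

We use a random-cluster representation of part of the potential. Let $b_q=a_q\pi^{-q}$. For $t\in\Z$ we have $\mathbf 1_{t\ne0}=\frac1{2\pi}\int_{-\pi}^\pi(1-\cos\theta t)\,d\theta$. By \eqref{levy}, the function $\frac12|t|^q-b_q\mathbf 1_{t\ne0}$ is therefore of cosine type on $\Z$. Put
\[
H_0=H-b_q\beta\sum_{i<j}J_{ij}\mathbf 1_{\phi_i\ne\phi_j},
\]
so that $H_0-H/2$ is of cosine type.

Given $\phi\sim\mu_N$, open each edge $\{i,j\}$ with $\phi_i=\phi_j$ independently with probability $1-e^{-b_q\beta J_{ij}}$. Edges with both ends outside $\Lambda_N$ are always open, and all remaining edges are closed. Given the open edges, the law of $\phi$ is proportional to $e^{-H_0}$, restricted to functions that are constant on clusters. For disjoint sets $A,A'$ we write $J(A,A')=\sum_{i\in A,\,j\in A'}J_{ij}$.

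\begin{lemma}\label{open}
Let $\beta$ be large. Condition on the states of all edges other than $\{i,j\}$, and let $A,A'$ be the clusters of $i,j$ formed by those edges. If $A=A'$ or $J(A,A')\ge\frac1{16}$, then $\{i,j\}$ is closed with conditional probability at most $e^{-b_q\beta J_{ij}/2}$.
\end{lemma}

\begin{proof}
We may assume that the edge meets $\Lambda_N$. Let $P$ be the law of $\phi_i-\phi_j$ given the other edges and given that $\{i,j\}$ is closed. The conditional probability in question is
\[
\big(1+P(0)(e^{b_q\beta J_{ij}}-1)\big)^{-1}\le e^{-P(0)b_q\beta J_{ij}} .
\]
So it suffices to show that $P(0)\ge\frac12$. This is clear if $A=A'$.

Otherwise, on functions that are constant on clusters, $H_0-\frac\beta{64}|\phi_i-\phi_j|^q$ is of cosine type and is at least $H/4$. Let $\widetilde P$ be the law of $\phi_i-\phi_j$ for this Hamiltonian. Its characteristic function is non-negative, so $\widetilde P(k)\le\widetilde P(0)$ for all $k$. Since $P(k)$ is proportional to $e^{-\beta|k|^q/64}\widetilde P(k)$, we get
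\[
P(0)\ge\Big(\sum_{k\in\Z}e^{-\beta|k|^q/64}\Big)^{-1}\ge\frac12 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Let $K_k=2^{k+5}$, $L_0=1$ and $L_{k+1}=K_kL_k$. Put $\vartheta_k=\prod_{l<k}(1-2/K_l)$, and note that $\vartheta_k\ge\frac78$. A \emph{$k$-block} is a set $[jL_k,(j+2)L_k)\cap\Z$ with $j\in\Z$. It is \emph{good} if the open edges contained in it form a cluster with at least $2\vartheta_kL_k$ sites, and \emph{bad} otherwise. We call this cluster the large cluster of the block. The large clusters of two consecutive good blocks intersect, since the blocks share $L_k$ sites and each cluster misses at most $L_k/4$ sites.

Let $u_k$ be the supremum of the conditional probability that a $k$-block is bad, taken over all $k$-blocks and all states of the edges not contained in the block. By Lemma \ref{open}, $u_0\le\epsilon_0:=e^{-b_q\beta/2}$.

\textbf{Step 1: Renormalisation.} Write $K=K_k$ and $L=L_k$. Fix a $(k+1)$-block and condition on the edges not contained in it. Let $B_0,\dots,B_{2K-2}$ be its $k$-blocks. Those with even index partition it. The probability that two disjoint $k$-blocks are bad is at most $2K^2u_k^2$.

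If no $k$-block is bad, the $(k+1)$-block is good. In the remaining case the bad ones are among $B_j,B_{j+1}$, where $B_j$ is the first bad one. The large clusters of $B_0,\dots,B_{j-1}$ then lie in one cluster, and those of $B_{j+2},\dots,B_{2K-2}$ lie in one cluster. If $j\le1$ or $j\ge2K-3$, one of these two clusters has at least $2(K-2)\vartheta_kL$ sites, and the $(k+1)$-block is good. For other $j$, the block is good if the two clusters are connected.

So let $d=\lfloor\frac12\min\{j,2K-2-j\}\rfloor\ge1$. Let $A$ and $A'$ be the unions of the large clusters of $B_{j-2a}$ and of $B_{j+2a}$, respectively, over $1\le a\le d$. Each large cluster has at least $3L/2$ sites, and sites of $B_{j-2a}$ and $B_{j+2a'}$ are at distance at most $3(a+a')L$. Hence
\[
J(A,A')\ge\frac14\sum_{a,a'=1}^d\frac1{(a+a')^2}\ge\frac1{16}\max\{1,\log(d+1)\}.
\]
Edges between $A$ and $A'$ are longer than $2L$, so they lie in no $k$-block. Condition on the edges inside the $k$-blocks and apply Lemma \ref{open} successively. All edges between $A$ and $A'$ are closed with probability at most $(d+1)^{-b_q\beta/32}$. Each value of $d$ arises from at most four values of $j$. For large $\beta$ we obtain
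\[
u_{k+1}\le2K_k^2u_k^2+4u_k\sum_{d\ge1}(d+1)^{-b_q\beta/32}\le2^{2k+11}u_k^2+\frac{u_k}{16}.
\]
If $\epsilon_0\le2^{-15}$, induction gives $u_k\le8^{-k}\epsilon_0$.

\textbf{Step 2: Conclusion.} Let $B^k=[0,2L_k)\cap\Z$. Let $E_k$ be the event that, for every $l\ge k$, all $l$-blocks in $B^{l+1}$ are good. Its complement has probability at most
\[
\sum_{l\ge k}2K_lu_l\le2^7\,4^{-k}\epsilon_0 .
\]
On $E_k$, the large clusters of the blocks $B^l$, $l\ge k$, are nested. Hence some $j\in B^k$ lies in an infinite cluster, and $\phi_j=0$. On $E_0$ we can take $j=0$. Thus $p_N\ge1-2^7\epsilon_0\ge\frac12$.

Now condition on an edge configuration in $E_k$. By monotonicity, the conditional second moment of $\phi_0=\phi_0-\phi_j$ is at most the second moment of $\phi_0-\phi_j$ in the chain at inverse temperature $\beta/2$. By Section 3, this is at most $C\log^{2/q}(2L_k)\le C(k+1)^{4/q}$. Summing over the smallest $k$ for which $E_k$ occurs, we get
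\[
\mu_N(\phi_0^2)\le C\sum_{k\ge0}4^{-k}(k+1)^{4/q}<\infty .\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

It remains to combine the three preceding sections and to prove tightness up to the critical point.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: The critical point.} Let $p_\infty=\lim_Np_N$, which is non-decreasing in $\beta$. If $p_\infty=0$, then \eqref{R} holds. The converse is part of Proposition \ref{lower}. So the set of $\beta$ with $p_\infty=0$ is the set where \eqref{R} holds. This set is open, because each $p_m$ is continuous in $\beta$. It contains all small $\beta$, because $p_m\le1$, and it is bounded by Proposition \ref{low}. Hence it equals $(0,\beta_c)$ for some $\beta_c\in(0,\infty)$.

\textbf{Step 2: Proof of (i).} Let $\beta<\beta_c$. By \eqref{up2} and Propositions \ref{asym} and \ref{lower},
\[
g_N\big(z/\sqrt{\rho(N)}\big)\to e^{-z^2/4}.
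\]
This is the central limit theorem for $\phi_0$, and the convergence is locally uniform in $z$. Fatou's lemma gives $\liminf\mu_N(\phi_0^2)/\rho(N)\ge\frac12$. The reverse bound follows from \eqref{up2} and Proposition \ref{asym}.

For the increments, apply Lemma \ref{two} with $m=r/\log r$. Since $\rho(m)/\rho(r)\to1$,
\[
\limsup_{r\to\infty}\mu_N\Big(\cos\frac{z(\phi_r-\phi_0)}{\sqrt{\rho(r)}}\Big)\le e^{-z^2/2}.
\]
The opposite bound follows from \eqref{up1} and Proposition \ref{asym}. This proves the second central limit theorem. The normalised second moments are bounded, so the moments of order $q<2$ converge. Finally, $\gamma_q\rho(r)^{q/2}=\log r/(\pi^2\beta)$.

With real heights, the characteristic functions are at most those for integer heights, and Proposition \ref{upper} still applies. So (i) holds for real heights when $\beta<\beta_c$. Rescaling the heights extends this to every $\beta$.

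\textbf{Step 3: Tightness for $\beta\ge\beta_c$.} For $s>0$, the function $e^{-st^2}$ is an average of cosines. By monotonicity in the domain, the decreasing limit
\[
h(s)=\lim_{N\to\infty}\mu_N(e^{-s\phi_j^2})
\]
exists and does not depend on $j$. Moreover, $h(s)\ge p_\infty>0$.

Fix an integer $m\ge1$, let $j=m+1$, and let $N\ge j$. By \eqref{bc},
\[
\mu_N\big(e^{-s\phi_0^2}e^{-s'\phi_j^2}\big)\le\mu_m(e^{-s\phi_0^2})\,\mu_N(e^{-s'\phi_j^2}).
\]
We have $e^{-s\phi_0^2}\phi_j^2\le2/s+2(\phi_j-\phi_0)^2$. By \eqref{up1}, the left-hand side above is therefore at least
\[
\mu_N(e^{-s\phi_0^2})-s'(2/s+2R_j).
\]
Let $N\to\infty$, then $s'\to0$, and then $m\to\infty$. We obtain $h(s)\le h(s)h(0+)$, and so $h(0+)=1$. Since $\mu_N(e^{-s\phi_j^2})\ge h(s)$, every height is tight.

For finitely supported $t$, monotonicity in the domain shows that $\mu_N(\cos\ip t\phi)$ converges, and that the limit is invariant under translations of $t$. Hence $\mu_N$ converges to a translation invariant probability measure $\mu$, with $\mu(\phi_0=0)=p_\infty>0$.

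\textbf{Step 4: Bounded variance.} For large $\beta$ this is Proposition \ref{low}. Let $q\ge1$ and $\beta\ge\beta_c$, and put $P(k)=\mu_N(\phi_0=k)$. We use the log-concavity of $P$, which is standard for convex potentials (cf.\ \cite{Sh}), and recall the argument.

Suppose that $\phi_0=k+1$ and $\phi_0'=k-1$. The functions $(\phi-1)\vee\phi'$ and $\phi\wedge(\phi'+1)$ vanish outside $\Lambda_N$ and equal $k$ at the origin. By convexity of $|t|^q$, their total energy is at most $H(\phi)+H(\phi')$. The four functions theorem \cite{AD} states that, for non-negative functions on a distributive lattice, the inequalities $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ imply $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Applied on $\Z^{\Lambda_N}$ with $x=\phi-1$ and $y=\phi'$, it gives
\[
P(k+1)P(k-1)\le P(k)^2 .
\]
Thus $P$ is even and log-concave, with $P(0)\ge p_\infty$. For $K=\lceil2/p_\infty\rceil$ we have $P(K)\le(2K+1)^{-1}\le P(0)/4$. It follows that $P(k)\le4^{-|k|/K}$ for $|k|\ge K$, uniformly in $N$. This completes the proof of (ii).
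\end{proof}

\end{document}
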